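# Finding Stable Trees in Fair Single-Source Connection Games is PLS-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Can selfish agents who connect to a common target actually find a stable network? In the fair single-source connection game of Anshelevich et al. (FOCS'04) stable trees always exist, but it has remained open whether one can be computed in polynomial time. We show that this problem is PLS-complete. This holds already for broadcast games, where the host graph is undirected and every node is an agent, and even if all nodes are within two hops of the target. It also holds for $(1+n^{-\delta})$-approximate equilibria, for every fixed $\delta>0$.

Moreover, we show that there are initial trees from which every sequence of improving moves to an equilibrium is exponentially long, and that finding a reachable equilibrium is PSPACE-hard. On the way we prove PLS-completeness for metric facility location games with fair cost sharing.

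## 1 Introduction

Sharing the cost of a network is a basic problem in Algorithmic Game Theory. In the *fair connection game* [1], each agent selects a path between her terminals in a weighted host graph, and the users of an edge split its cost evenly. In the *single-source* version all agents connect to the same root, and equilibrium networks are trees.

Bilò, Friedrich, Lenzner, Melnichenko and Molitor [2] study how such trees emerge when edge costs depend on the topology. Their game may lack equilibria. The classical game with fixed edge costs looks much better behaved: improving moves always converge, and in broadcast games some equilibrium is within a constant factor of the optimum [4]. However, these guarantees explain self-organization only if an equilibrium can be found in reasonable time.

This paper shows that in the classical game finding any equilibrium, whatever its cost, is as hard as any local search problem.

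### 1.1 Model, Definition, Notation

A *broadcast game* is given by a connected undirected host graph with positive rational edge costs, a root $r$, and $n$ further nodes, called agents. Each agent selects a simple path to $r$. For each edge on it she pays the edge cost divided by the number of its users. In a *multicast game* only some nodes are agents.

A unilateral change that strictly lowers an agent's cost is an *improving move*. A profile without improving moves is a *pure Nash equilibrium (NE)*. It is an *$\alpha$-NE* if no agent can lower her cost by a factor greater than $\alpha$.

A *sharing function* is a strictly decreasing function $\varphi:\{1,2,\dots\}\to(0,1]\cap\mathbb Q$ such that $\varphi(k)$ is computable in time polynomial in $k$. A *facility game* for $\varphi$ has clients and facilities. Each facility $f$ has a cost $c_f>0$ and a set of clients, called its *members*. Each client chooses one facility of which she is a member. If $p$ is one of $k$ clients at $f$, her *payoff*, which she maximizes, is
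$$\pi_{pf}-c_f\,\varphi(k),$$
where $\pi_{pf}$ is a given rational number. Up to an additive constant, $-\pi_{pf}$ is a connection cost. Thus $\varphi(k)=1/k$ gives the *fair facility location game*.

A *scale* of client $p$ is a number $M_p$ with $M_p\ge c_f+|\pi_{pf}|$ for all her facilities $f$. A game with given scales is *$Q$-separated* if, for every $p$, the cost of each of her facilities and each positive difference between two of her possible payoffs is at least $M_p/Q$.

All these games have a potential function [16], and best responses are computable in polynomial time. Hence finding a NE or an $\alpha$-NE belongs to PLS. We reduce from the PLS-complete problem FLIP [13]: given a circuit computing $\mathit{val}:\{0,1\}^\ell\to\{0,\dots,2^m-1\}$, find a string whose value cannot be increased by flipping one bit.

We identify $m$-bit strings with numbers, most significant bit first. The *Tseitin formula* of a circuit with one output is the usual CNF formula with an auxiliary variable for every gate. It holds exactly if these variables have the correct gate values and the output is 1.

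### 1.2 Related Work

The quality of equilibria in fair connection games has been studied intensively. Anshelevich et al. [1] bound the Price of Stability by the $n$-th harmonic number. Bilò, Flammini and Moscardelli [4] prove a constant bound for broadcast games, and Mamageishvili [14] recently proved $O(\log\log n)$ for undirected multicast games. The quality of equilibria reached by natural dynamics is analyzed in [6, 7, 8]. These results do not give polynomial-time algorithms for finding an equilibrium.

Computing a NE of a congestion game is PLS-complete [10]. Closest to our work, Syrgkanis [20] proves PLS-completeness for fair connection games on directed graphs, and Bilò, Flammini, Monaco and Moscardelli [3] prove it for undirected graphs. Both results concern arbitrary terminal pairs. For a single source, minimizing the potential is NP-hard [8] (see also [11]), but this says nothing about finding an arbitrary NE. To the best of our knowledge, that problem was open even on directed host graphs.

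For fair facility location, Hansen and Telelis [12] show that some improvement sequences are superpolynomially long. Facility games are tractable without connection costs [20]. They are also tractable if a client's cost increases with the load [15].

We use several known ideas. Evaluating a circuit through geometrically decreasing weights is standard in PLS reductions [13, 17]. Copies of a circuit at many different weights appear in the inapproximability proof of Skopalik and Vöcking [19]. Our binary search with refutable negative answers is in the spirit of the characterization of PLS by Buss and Krajíček [5]. Local search with lexicographic priorities is studied by Scheder and Tantow [18].

### 1.3 Our Contribution

Our main result is that computing a $(1+n^{-\delta})$-NE of a broadcast game is PLS-complete for every fixed $\delta>0$ (Theorem 9). This settles the complexity of exact equilibria in broadcast games and in directed and undirected multicast games. It also excludes a fully polynomial approximation scheme for equilibria, unless all of PLS is solvable in polynomial time. In contrast, such a scheme exists for symmetric congestion games with bounded jumps [9].

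We further show that facility games are PLS-complete for every sharing function (Theorem 8). Finally, we prove unconditionally that the agents may need exponentially many improving moves, however these moves are scheduled, and we show that finding a reachable NE is PSPACE-hard (Theorem 12).

The main obstacle is that a client interacts with others at only one facility at a time. An expensive facility can easily control a cheap one, but a hardness proof also needs influence in the other direction. We obtain it from expensive facilities that can be filled up to their last member, and emptied again, with almost no gain or loss for anyone. Cheap facilities then decide which expensive facility is ready to be completed.

## 2 Structure of Equilibrium Trees in Two-Level Host Graphs

We start by embedding facility games into broadcast games. Let $\Gamma$ be a facility game for $\varphi(k)=1/(k+1)$, with scales $M_p$ and with $N$ clients and facilities in total.

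The host graph $H(\Gamma)$ has a root $r$ and one node for each facility and each client. Each facility $f$ has an edge $\{f,r\}$ of cost $c_f$. Each member $p$ of $f$ has an edge $\{p,f\}$ of cost $L_p-\pi_{pf}$, where $L_p:=4NM_p$.

A profile is *direct* if every facility uses its edge to $r$ and every client uses a path of two edges. Direct profiles correspond to profiles of $\Gamma$. Agent $f$ shares the edge $\{f,r\}$ with its $k$ clients, so in a direct profile client $p$ pays $L_p$ minus her payoff. This is at most $L_p+M_p\le5NM_p$.

**Lemma 1.**

(a) *Every NE of $H(\Gamma)$ is direct and is a NE of $\Gamma$.*

(b) *If $\Gamma$ is $Q$-separated, the same holds for every $(1+\frac1{6NQ})$-NE of $H(\Gamma)$.*

(c) *If all scales are equal, the improving moves from a direct profile are exactly the improving moves of $\Gamma$.*

*Proof.* In a profile that is not direct, some agent's path continues from its first facility $f$ to a client $p'$. For this edge she pays at least $(L_{p'}-M_{p'})/N\ge3c_f$. Going from $f$ straight to $r$ saves her at least $2c_f$. This proves (a).

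Her new cost is at most $c_f$ if she is $f$, and at most $5NM_p$ if she is a client $p$. In a $Q$-separated game both bounds are at most $5NQc_f$. Likewise, an improving move of $p$ in $\Gamma$ saves at least $M_p/Q$ and leaves her a cost of at most $5NM_p$. Each of these moves improves by a factor of at least $1+\frac1{5NQ}$, which proves (b).

For (c), write $M$ and $L$ for the common values of $M_p$ and $L_p$. A facility $f$ that deviates from a direct profile pays at least $3c_f$, so it does not improve. A client who routes through another client uses at least two client–facility edges alone. She pays at least $2(L-M)>L+M$, so she does not improve either. ∎

## 3 Guided Formulas

In this section we introduce an intermediate search problem and prove that it is PLS-hard.

A *guided system* consists of a *guide* and of CNF formulas on disjoint sets of variables, called *blocks*. No clause contains a variable twice.

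The guide works in polynomially many rounds. In each round it applies a given constant-depth circuit of unbounded fan-in to the bits it has computed or learned so far. The circuit selects a possibly empty set of variables to *inspect*, and a *wish* in $\{0,1\}$ for each of them. Only then does the guide learn their values. Any polynomial-time computation can be spread over several rounds.

Each block has a fixed interval of rounds, its *window*. Whatever values are learned, each variable must be inspected exactly once, and within the window of its block.

Consider an assignment that satisfies all blocks. A variable is *stuck* if flipping it falsifies a clause. The assignment is *settled* if, when the guide runs on it, every variable that differs from its wish is stuck.

A block is *guarded* if it has a variable $z$, its *guard*, such that every clause contains $\neg z$. A system is *narrow* if the lengths of its windows are bounded by an absolute constant.

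**Theorem 2.** *FLIP reduces in polynomial time to finding a settled assignment of a narrow guided system whose blocks are all guarded.*

*Proof.* The guide performs a binary search on the objective value. Each question is repeated in a chain of blocks, along which a witness can be passed back.

Let $\psi(\tau,W)$ be the Tseitin formula for the test $\mathit{val}(x)\ge\tau$. Here $\tau$ has $m$ bits, and $W$ consists of $x$ and the auxiliary variables. Write $W(\tau,x)$ for $x$ together with the correct gate values.

For $1\le j\le m$ and $j\le h\le R$, with $R$ chosen below, block $B(j,h)$ is a fresh copy of $\psi$ with its own guard $z$. The literal $\neg z$ is added to every clause. Let $b_j$ be the value of the guard of $B(j,j)$, and put
$$\tau_j:=(b_1,\dots,b_{j-1},1,0,\dots,0).$$

In stage $h=1,\dots,R$ the guide performs four rounds, in parallel for all $j\le\min\{h,m\}$. Note that it already knows $\tau_j$.

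1. Inspect $\tau$ in $B(j,h)$ with wish $\tau_j$.
2. Inspect the guard of $B(j,h)$, with wish 1 if $\tau=\tau_j$ and wish 0 otherwise.
3. If this guard is 1, inspect $W$ in $B(j,h)$ with wish $0\dots0$.
4. If $h>j$ and the guard of $B(j,h-1)$ is 0, inspect $W$ in $B(j,h-1)$. The wish is the string learned in round 3, or $0\dots0$ if none was learned.

After stage $m$ the guide knows $b=(b_1,\dots,b_m)$. It also knows the string $x^*$ stored as $x$ in $B(j,j)$, for the last $j$ with $b_j=1$. If $b=0$, let $x^*=0\dots0$.

Let $x'$ be the first improving neighbor of $x^*$, or $x^*$ itself if there is none. Choose a polynomial $R$ so large that the guide can compute all strings $W(\tau_j,x')$ during stages $m+1,\dots,R$. In a final round it inspects $W$ in each $B(j,R)$ whose guard is 0, with wish $W(\tau_j,x')$. Every window has at most eight rounds.

Consider a settled assignment and a block $B(j,h)$. Suppose that $\tau\ne\tau_j$. Then the guard has wish 0. A guard of value 1 is never stuck, so the guard is 0. But then no bit of $\tau$ is stuck, a contradiction. Hence $\tau=\tau_j$, and the guard has wish 1. There are two cases.

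- If the guard is 1, then $\psi(\tau_j,W)$ holds.
- If the guard is 0, then $W$ equals its wish. Since the guard is stuck, $\psi(\tau_j,W)$ fails.

Consequently, if $h>j$ and $B(j,h)$ has guard 1, then so does $B(j,h-1)$. The first case also gives $\mathit{val}(x^*)\ge b$.

Suppose that $x^*$ is not a local optimum. Then $\mathit{val}(x')>b$. At the first position $j$ where these numbers differ, we have $b_j=0$ and $\mathit{val}(x')\ge\tau_j$. The second case is therefore impossible for $B(j,R)$, so its guard is 1. Following the chain back gives $b_j=1$, a contradiction. ∎

## 4 Simulation of Guided Formulas by Facility Games

Fix a sharing function $\varphi$ and a guided system. We construct in polynomial time a facility game $\Gamma$ with two parts. One part stores an assignment, and the other evaluates a circuit that runs the guide.

### 4.1 Items and the Dispatcher

The *items* of a block are its variables and its clauses. The possible *values* of a variable are 0 and 1, and those of a clause are its literals. A clause with value $\lambda$ *conflicts* with a variable $v$ with value $a$ if $v=a$ falsifies $\lambda$.

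Every item $i$ has three clients $p_{i,0},p_{i,1},p_{i,2}$, called *carriers* and indexed modulo 3, and one client called its *sentinel*. Every conflict has one client, called its *lock*. The facilities of item $i$ are the following.

- For each value $a$ and each *phase* $t\in\mathbb Z_3$ there is a *value facility* $F(i,a,t)$. Its members are a new client called its *key*, the locks of all conflicts involving $(i,a)$, and the carriers $p_{i,t}$ and $p_{i,t+1}$.
- The *alarm facility* $A(i)$ has the members $p_{i,0}$, $p_{i,1}$ and the sentinel. Its phase is 0.

In a value facility with $s$ members, the key has *quota* 1, the locks have the distinct quotas $2,\dots,s-2$, and both carriers have quota $s-1$. Carriers, sentinels, locks and keys are the *block clients*. Each of them also has a private facility, her *home*.

A facility is *full* if all its members choose it. Any two facilities of an item share a carrier, so at most one of them is full. Item $i$ *has value $a$* if some $F(i,a,t)$ is full. Because of the locks, these values never conflict. Hence a profile in which all items have values *encodes* a satisfying assignment.

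The *dispatcher* is a procedure that can *call* block clients and learn whether they *answer*. It uses two operations.

- To *test* a value facility, it calls the key. If she does not answer, the test is *positive*, and it calls all other members and ignores their answers.
- To *read* item $i$ with wish $w$, it tests all $F(i,a,t)$ with $a\ne w$. The *report* is $\bot$, with phase 0, if the sentinel of $i$ has not answered in step (D1) below. Otherwise it is the value and phase of the first positive test. If no test is positive, it is $w$.

The dispatcher simulates the guide and treats each block as follows.

**(D1)** Just before the window, it calls all sentinels of the block. The block is *damaged* if one of them does not answer.

**(D2)** When the guide inspects a variable, the dispatcher reads it with the guide's wish, or with wish 0 if the block is damaged. It hands the reported value to the guide, replacing $\bot$ by 0.

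**(D3)** Just after the window, it reads all clauses with the following wishes.

- If the block is damaged and has a guard $z$, every wish is $\neg z$.
- Suppose the block is undamaged, the reported assignment satisfies it, and some variable differs from its wish without being stuck. Let $v$ be the first such variable. The wish of each clause is its first true literal not involving $v$. This literal exists because $v$ is not stuck.
- In all other cases the wish of each clause is its first literal.

**(D4)** An item $i$ of the block is *movable* if its report differs from its wish $w$ and $(i,w)$ conflicts with no report. If there is a movable item, the dispatcher takes the first one, with reported phase $t$, and declares $F(i,w,t+1)$ the *target* of the block. Finally, it tests all untested value facilities of the block except the target.

Thus a target is never tested, and every other value facility is tested exactly once.

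### 4.2 Gates and Payoffs

We write the dispatcher as a circuit with layers $1,2,\dots$. Each gate has a possibly empty set of input gates in the two preceding layers. It is *active* if all its inputs have value 0. There are two kinds of gates.

- A *plain gate* has value 1 exactly if it is active.
- A *calling gate* names a block client. It calls her exactly if it is active, and it has value 1 exactly if it is active and she answers.

Plain gates are NOR gates, and double negations pass values on to later layers. Steps (D1)–(D4) need only constant depth per round, since formulas can be evaluated, and the first index with a given property can be selected, in constant depth. So the circuit has polynomial size and $O(1)$ layers per round. In a narrow system the calling gates of each block lie in $O(1)$ consecutive layers.

Each gate becomes a facility. For each input $g'$ of a gate $g$ there is a client, called a *wire*, whose only facilities are $g'$ and $g$. The members of a gate are ordered: first its incoming wires, then its named client if it has one, and then its outgoing wires. The *quota* of a member is her position in this order.

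Let $\Lambda$ be the largest number of members of any facility, and put $\varphi(0):=2$. Let $\beta$ be the least positive integer such that
$$\varphi(q-1)-\varphi(q)\ge16/\beta\qquad\text{for }1\le q\le\Lambda,$$
and let $\theta_q:=(\varphi(q-1)+\varphi(q))/2$. For a block whose first and last calling gates lie in layers $d_1$ and $d_2$, put
$$K:=\beta^{1-d_1},\qquad\varepsilon:=\beta^{-d_2-1}.$$

The table gives the payoff of a member with quota $q$ when $k$ clients, including herself, are at the facility. All numbers have polynomially many bits.

| Facility | Cost $c$ | Payoff |
|---|---|---|
| gate in layer $d$ | $\beta^{-d}$ | $c(\theta_q-\varphi(k))$ |
| $F(i,a,t)$ with $s$ members | $K/(\varphi(s-1)-\varphi(s))$ | $c(\varphi(q)-\varphi(k))+2\varepsilon$, plus another $\varepsilon$ for $p_{i,t}$ |
| $A(i)$ | $K/(\varphi(1)-\varphi(3))$ | carriers: $c(\varphi(1)-\varphi(k))+\varepsilon$; sentinel: $c(\theta_3-\varphi(k))$ |
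| home | $\varepsilon$ | $0$ |

A payoff of a block client is *small* if it lies in $[0,3\varepsilon]$. It is *medium* if its absolute value lies in $[8\varepsilon,2K/\beta]$, and *large* if its absolute value is at least $8K/\beta$. Value and alarm facilities cost at least $K$, so the table gives the following facts.

**(P1)** At a gate in layer $d$ the payoff is positive if $k\ge q$ and negative otherwise. Its absolute value lies in $[8\beta^{-d-1},2\beta^{-d}]$. In particular, it is medium for a block client.

**(P2)** At a value facility the payoff is large and negative if $k<q$. It is $2\varepsilon$ or $3\varepsilon$ if $k=q$, and it is large and positive if $k>q$. If $F(i,a,t)$ is full, then $p_{i,t}$ gets $K+3\varepsilon$ and $p_{i,t+1}$ gets $K+2\varepsilon$.

**(P3)** At $A(i)$ the sentinel's payoff is large, and it is positive exactly if $A(i)$ is full. A carrier gets between $\varepsilon$ and $K+\varepsilon$ there, and she gets $\varepsilon$ if she is alone.

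### 4.3 Properties of Equilibria

For Lemmas 3–6, fix a NE of $\Gamma$. Every block client has a nonnegative payoff, since she can go home. We run the circuit, and hence the dispatcher, by letting a client answer at a calling gate exactly if she chooses that gate.

**Lemma 3.** *A block client can be at a gate only if that gate is active. A called client has a medium or large payoff.*

*Proof.* By (P1), the payoffs of an outgoing wire of $g$ are greater in absolute value at $g$ than at her other facility. So she is at $g$ exactly if choosing $g$ gives her a positive payoff.

Call the members of $g$ other than its incoming wires *followers*. Suppose some follower is at $g$, and let $q$ be the largest quota of such a follower. Her payoff is positive, so at least $q$ clients are at $g$. All of them have quota at most $q$, so they are exactly the first $q$ members. Conversely, an outgoing wire is at $g$ whenever all members before her are.

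Hence all outgoing wires are at $g$ if all incoming wires and the named client, if any, are at $g$. Otherwise no outgoing wire is at $g$. Induction on the layers now gives two statements: all incoming wires are at $g$ exactly if $g$ is active, and an outgoing wire is at $g$ exactly if $g$ has value 1.

So the named client can be at $g$ only if $g$ is active. If $g$ is active, choosing it gives her a positive medium payoff. ∎

Keys and sentinels are called at most once. By Lemma 3, a called key or sentinel either answers or is at her value or alarm facility. By (P3), the sentinel of $i$ therefore fails to answer exactly if $A(i)$ is full. The next lemma shows that tests are reliable too.

**Lemma 4.** *A tested facility is full if the test is positive, and it is empty otherwise. In particular, a carrier or lock is called only if she is at a full facility.*

*Proof.* Let the facility have $s$ members, of which $k$ are present. By (P2), all present members have quota at most $k$.

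Suppose that the key answers and that $k\ge1$. If $k\le s-2$, then only $k-1$ members other than the key have quota at most $k$, which is impossible. So $k=s-1$. But then the key can exchange her medium payoff for a large positive one by joining, a contradiction.

Now suppose that the key does not answer. Then $k\ge1$ and all members are called. If $k\le s-1$, then only $k-1$ members have quota below $k$, so some present member has quota exactly $k$. Her payoff is small, which contradicts Lemma 3. ∎

The following lemma is the core of the simulation. It uses the three carriers in rotation, so that every change of value is a strict improvement for one of them.

**Lemma 5.** *Every item $i$ has exactly one full facility. Its report is $\bot$ if this facility is $A(i)$, and it is the value of $i$ otherwise. No item is movable.*

*Proof.* Suppose that no facility of $i$ is full. Then its report equals its wish, so it does not own a target. Hence all its value facilities are tested and empty, and its carriers are not called.

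By Lemma 3, each of $p_{i,0}$ and $p_{i,1}$ is at home or at $A(i)$. By (P3) both are at $A(i)$. Then the sentinel improves by joining them, a contradiction. So exactly one facility of $i$ is full. The claim on reports follows from Lemma 4, and a report that differs from the wish also has the correct phase.

Now suppose that some block has a target $f=F(i,w,t+1)$. The full facility of $i$ has phase $t$, so it contains $p_{i,t}$ and $p_{i,t+1}$. Let $Z$ consist of the members of $f$ other than $p_{i,t+1}$, that is, its key, its locks and $p_{i,t+2}$.

No client in $Z$ is at a full value or alarm facility. For the locks this holds because $i$ does not have value $w$ and no item has a value that conflicts with $(i,w)$. By Lemma 4, and since $f$ is not tested, no client in $Z$ is called or is at another value facility.

So a client in $Z$ who is not at $f$ is either at home, or she is $p_{i,t+2}$ and is alone at $A(i)$. In both cases she gets at most $\varepsilon$. Among such clients, the one with the smallest quota in $f$ would get at least $2\varepsilon$ by joining $f$. Hence all of $Z$ is at $f$.

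Carrier $p_{i,t+1}$ currently gets at most $K+2\varepsilon$. By moving to $f$ she makes it full and gets $K+3\varepsilon$, a contradiction. ∎

**Lemma 6.** *No guarded block is damaged. If no block is damaged, the NE encodes a settled assignment.*

*Proof.* By Lemma 5, an item has its wished value whenever that value conflicts with no current value.

Suppose that a block with guard $z$ is damaged. The wish $z=0$ is in no conflict, so $z$ has value 0. Then every clause has its wished value $\neg z$. Then every other variable has its wished value as well. So no alarm facility of the block is full, a contradiction.

If no block is damaged, all items have values. They encode a satisfying assignment, and the dispatcher simulates the run of the guide on it. Suppose that in some block a variable differs from its wish without being stuck, and let $v$ be the first such variable. The wishes in (D3) are true literals, so all clauses of the block have their wished values. None of these involves $v$. Hence $v$ is movable, a contradiction. ∎

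For approximate equilibria we need one more property of the construction.

**Lemma 7.** *If the system is narrow and $\varphi(k)=1/(k+1)$, then $\Gamma$ with its smallest possible scales is $Q$-separated for a polynomially bounded $Q$.*

*Proof.* Here $\beta=16\Lambda(\Lambda+1)$ is polynomially bounded. Put $\eta_p:=\varepsilon$ for a block client $p$, and $\eta_p:=\beta^{-d}$ for a wire $p$ leaving layer $d$.

Wires span at most two layers, and narrowness gives $K/\varepsilon=\beta^{O(1)}$. Consider the costs $c_f$ of the facilities of $p$, the numbers $\pi_{pf}$, and the possible payoffs of $p$. By the table, each of them equals $\eta_p$ times a fraction with polynomially bounded numerator and denominator. Thus $M_p/\eta_p$ is polynomially bounded, while each of these costs and each positive payoff difference is at least $\eta_p$ divided by a polynomial. ∎

## 5 Complexity of Equilibrium Trees

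We now combine these tools. We first consider computing an arbitrary equilibrium, and then reaching one by improving moves.

### 5.1 Computing an Equilibrium

**Theorem 8.** *For every sharing function, computing a NE of a facility game is PLS-complete. In particular, this holds for fair facility location games with metric connection costs.*

*Proof.* The first claim follows from Theorem 2 and Lemma 6.

For the second, take $\varphi(k)=1/k$ and a common scale $M$. Let the connection cost of $p$ to $f$ be $4M-\pi_{pf}$ if $p$ is a member of $f$, and $6M$ otherwise. A member pays at most $5M$ in total, so in a NE every client chooses a facility of which she is a member. All connection costs lie in $[3M,6M]$, so they extend to a metric. ∎

**Theorem 9.** *For every fixed $\delta>0$, computing a $(1+n^{-\delta})$-NE of a broadcast game with $n$ agents is PLS-complete, and so is computing a NE. This holds even if the host graph is bipartite and every node is within two hops of the root.*

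*Proof.* Given an instance of FLIP, apply Theorem 2 and build $\Gamma$ for $\varphi(k)=1/(k+1)$. By Lemma 7 it is $Q$-separated for a polynomial $Q$.

Take $H(\Gamma)$ and attach new leaves to the root until $n\ge(6NQ)^{1/\delta}$. The new agents have only one strategy, and no other agent can use their edges. By Lemma 1(b), every $(1+n^{-\delta})$-NE yields a NE of $\Gamma$. By Lemma 6 this NE encodes a settled assignment, from which Theorem 2 recovers a solution of FLIP. ∎

Broadcast games are multicast games, so the theorem covers these as well. It also covers directed host graphs: if all edges are oriented towards the root, every profile is direct.

### 5.2 Reaching an Equilibrium

We first show that improving moves can change the encoded assignment only one variable at a time.

**Lemma 10.** *Given a satisfying assignment of any guided system, one can construct in polynomial time a profile of $\Gamma$ that encodes it and has the following properties. Every profile reachable by improving moves encodes a satisfying assignment, each move changes at most one variable, and every reachable NE encodes a settled assignment.*

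*Proof.* Give every clause a true literal as its value, and fill the corresponding value facilities of phase 0 for all items. Send all other block clients home, and place the wires arbitrarily.

Call a profile *proper* if all items have values and nobody has a negative payoff at a value facility. The initial profile is proper. We show that improving moves preserve this.

In a proper profile, a value facility that is not full contains at most one carrier. So if it has $k$ clients, their quotas are exactly $1,\dots,k$. A key or lock who joins it therefore gets at most $3\varepsilon$. A carrier who joins it gets a large positive payoff only if she makes it full.

No key, lock or carrier has a large negative payoff, so no improving move ends with a negative payoff at a value facility. Arrivals do not hurt the clients already there. It remains to consider a client who leaves a value facility with $s$ members and $k$ clients.

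- If her payoff is small, her quota is $k$ and the facility is not full. The remaining clients have quotas $1,\dots,k-1$.
- If her payoff is large, she can improve only if she is a carrier. Her facility is then full, and she gets at least $K+2\varepsilon$. By (P2) and (P3), she must be completing another value facility of the same item. The $s-1$ clients left behind have quotas at most $s-1$.

In both cases the profile stays proper, and at most one item changes its value. In a proper NE no block is damaged, so Lemma 6 applies. ∎

Next we encode a long computation. A *state* is an $\ell$-bit string of even parity. An *iteration instance* consists of a state $X_0$ and two circuits. The first computes a map $S$ from states to states. The second computes a nonnegative integer $T(X)$ such that $T(S(X))>T(X)$ unless $S(X)=X$. In the *state graph*, whose edges join $X$ to $S(X)\ne X$, every component is a tree with exactly one fixed point of $S$.

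**Lemma 11.** *From an iteration instance one can construct in polynomial time a guided system whose satisfying assignments each specify a current state, together with a satisfying assignment whose current state is $X_0$. A flip between satisfying assignments keeps the current state or moves it along an edge of the state graph. In a settled assignment the current state is a fixed point.*

*Proof.* Consider strings $u=(X,Y,\mu)$ with two $\ell$-bit registers and a two-bit mode $\mu$. Let $U$ be the set of those strings whose current register holds a state and which meet the requirement in the table. Here $\operatorname{dist}$ is the Hamming distance.

| $\mu$ | Current register | Requirement | Offset |
|---|---|---|---|
| 11 | $Y$ | $X$ is a state and $Y=S(X)$ | $0$ |
| 01 | $Y$ | none | $\ell+1-\operatorname{dist}(X,Y)$ |
| 00 | $X$ | $X=Y$ | $\ell+2$ |
| 10 | $X$ | none | $2\ell+3-\operatorname{dist}(Y,S(X))$ |

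By parity, flipping a bit of the current register leaves $U$. So a flip within $U$ can change the current state only between the modes 10 and 11, and then it follows an edge of the state graph.

Let $\mathit{val}(u)$ be $(2\ell+4)\,T(\text{current state})$ plus the offset. If the current state is not a fixed point, some flip within $U$ increases $\mathit{val}$: decrease the distance in the table if it is positive, and otherwise pass to the cyclically next row. Let $i(u)$ be the first such bit, and put
$$V(u):=2\,\mathit{val}(u)+1-u_{i(u)}.$$
If the current state is a fixed point, put $V(u):=2\,\mathit{val}(u)$. Flipping bit $i(u)$ increases $V$. Choose $m$ such that $V$ fits into $m$ bits.

*The formula.* There is one block. Its main variables are $u$, two $m$-bit strings $z$ and $y$, and a selector $\sigma_i$ for each bit $i$ of $u$. Put $\tau_j:=(y_1,\dots,y_{j-1},1,0,\dots,0)$.

For $0\le j\le m$, let $P_{ij}$ state that both strings obtained from $u$ by setting bit $i$ to 0 and to 1 lie in $U$ and, if $j\ge1$, that both have $V\ge\tau_j$. Its circuit reads only $y_1,\dots,y_{j-1}$ and the bits of $u$ other than $u_i$. Take the Tseitin formula of each $P_{ij}$, with private auxiliary variables. Add $\neg\sigma_i$ to each of its clauses, and also $\neg z_j$ if $j\ge1$. Finally, include the clause $\bigvee_i\sigma_i$.

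Every satisfying assignment has $u\in U$. The initial assignment has $u=(X_0,X_0,00)$, $z=y=0$ and correct auxiliary values, and only the selector of the first mode bit is 1.

*The guide.* For $j=1,\dots,m$, the guide inspects $z_j$ and then $y_j$. The wish for $z_j$ is 1 if $y$ and $z$ agree before position $j$, and 0 otherwise. The wish for $y_j$ is $z_j$.

It then inspects every bit of $u$ with wish $z_m$. Next it inspects the selectors, with wish 1 for $\sigma_{i(u)}$, if $i(u)$ is defined, and wish 0 for all others. Finally, it inspects the auxiliary variables and wishes for their correct values.

*Settled assignments.* Suppose that $y$ and $z$ first differ at position $j$. All later bits of $z$ have wish 0 and occur only negatively, so they are 0. Then $y_j$ is not stuck, a contradiction. Hence $y=z$, and every $z_j$ has wish 1. As some selector is 1, the last bit of $z$ that equals 1, if there is one, gives $V(u)\ge z$.

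All auxiliary values are correct. Indeed, either an added literal of $P_{ij}$ is true and its auxiliary variables are not stuck, or its Tseitin formula holds.

Suppose that the current state is not a fixed point, and let $i=i(u)$. Then $P_{i0}$ is true, and $P_{ij}$ is true whenever $V(u)\ge\tau_j$. This includes all $j$ with $z_j=1$. So $\sigma_i$ cannot be stuck at 0, and therefore $\sigma_i=1$. The other selectors then cannot be stuck at 1, so they are 0.

It follows that $u_i$ is not stuck, and hence $u_i=z_m$. The last bit of $V(u)$ is $1-u_i$, so $V(u)>z$. At the first position $j$ where these numbers differ, $z_j=0$ and $V(u)\ge\tau_j$. Thus $z_j$ differs from its wish without being stuck, a contradiction. ∎

**Theorem 12.** *There are broadcast games with $n$ agents and initial trees from which every sequence of improving moves that ends in a NE has length $2^{n^{\Omega(1)}}$. Moreover, given a broadcast game and an initial tree, it is PSPACE-hard to compute a NE that is reachable by improving moves.*

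*Proof.* Apply Lemma 11, Lemma 10 with $\varphi(k)=1/(k+1)$, and Lemma 1(c). Every sequence of improving moves from the initial tree to a NE induces a walk in the state graph from $X_0$ to the fixed point of its component. Each move contributes at most one step.

For the first claim, let a state be a binary counter with a parity bit. Let $X_0$ be zero, and let $S$ increment the counter until it is maximal. The walk has at least $2^{\ell-1}-1$ steps, and $n$ is polynomial in $\ell$.

For the second claim, let a state consist of a configuration of a deterministic polynomial-space machine, a sufficiently long step counter and a parity bit. Let $S$ perform one step and increment the counter, unless the machine has halted or the counter is maximal. The fixed point reveals whether the machine accepts. In both cases $T$ is the counter. ∎

## 6 Extensions for Future Work: Single Edges and Constant Factors

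In the tree connection game of [2], an agent selects only her first edge, and her subtree follows her when she moves. Our hardness result carries over to this strategy space when edge costs are fixed.

**Corollary 13.** *Computing a NE is PLS-hard also if each agent selects one incident edge and pays her fair share of the resulting path to the root, or an infinite cost if there is no such path.*

*Proof.* In $H(\Gamma)$, a facility $f$ that selects an edge to a client pays at least $3c_f$, while its edge to the root costs it at most $c_f$. Once all facilities select the root, the clients play $\Gamma$. So the equilibria are exactly those of $\Gamma$, and Theorem 8 applies. ∎

Our reduction uses facilities with polynomially many members, and it yields only an inverse polynomial gap. It leaves open whether a $(1+\varepsilon)$-NE of a broadcast game can be computed in polynomial time for every constant $\varepsilon>0$. It also leaves open the complexity of exact equilibria on planar host graphs and on host graphs of bounded degree.

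## 7 Conclusion

We have shown that a common target does not make equilibria of fair connection games easier to compute. Finding a stable tree is PLS-complete even for undirected broadcast games of depth two, and no schedule of improving moves reaches one quickly in general. In particular, the stable trees that witness the constant Price of Stability cannot be constructed in polynomial time, unless every problem in PLS can be solved in polynomial time.
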